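\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}

\title[Quasisymmetric planes in the Heisenberg group]{Quasisymmetric planes and H\"older coordinates in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30L05; Secondary 30L10, 53C17}
\keywords{Quasisymmetric embedding, universal space, Heisenberg group, H\"older equivalence problem, Legendrian graph}

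\begin{document}

\begin{abstract}
We show that the Euclidean plane embeds quasisymmetrically into the first Heisenberg group $\He$, with image of Assouad dimension arbitrarily close to the least possible value $3$. Thus $\He$ is a quasisymmetrically universal target for planar sets, and real hyperbolic $3$-space embeds quasi-isometrically into the complex hyperbolic plane. We also show that for every $\alpha<2/3$ there is a locally $\alpha$-H\"older homeomorphism from $\R^3$ onto $\He$. The exponent $2/3$ cannot be exceeded. This determines the critical exponent in Gromov's H\"older equivalence problem for $\He$, which was conjectured to be $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

A metric space $Y$ is a \emph{quasisymmetrically universal target} for a class of metric spaces if each member of the class embeds quasisymmetrically into $Y$. For instance, by Assouad's theorem, the spaces with a given doubling constant have a Euclidean space as a universal target \cite[Chapter 12]{Heinonen}. For a more specific class one hopes for a much smaller target.

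Chrontsios-Garitsis, Ioannidis, and Vellis \cite{CIV} found such targets for \emph{quasiconformal trees}, the doubling trees of bounded turning studied by Bonk and Meyer \cite{BM20,BM22}. The quasiconformal trees with uniformly separated branch points and valence at most $n$ all embed into one of them, and that tree embeds into $\R^2$. Two questions in \cite{CIV} ask for universal trees in wider settings. The bi-Lipschitz question was answered in the negative by Eriksson-Bique and Garg \cite{EG}, and the quasisymmetric one also has a negative answer (Remark \ref{rem:trees}). What persists is the universality of the ambient space: the plane receives these trees for all $n$ at once. This leads to the problem of comparing the homogeneous model spaces themselves. Which of them are universal for everything that the plane is universal for?

The first non-Euclidean case is the \emph{Heisenberg group} $\He$ with its Carnot--Carath\'eodory metric. It is homeomorphic to $\R^3$, has Hausdorff dimension $4$, and is the punctured boundary of the complex hyperbolic plane. See \cite{Gromov,HS} for many problems on mappings between $\He$ and Euclidean spaces. The group $\He$ contains plenty of lines, but the known facts about its surfaces suggest that it contains nothing resembling a plane. Lipschitz images of planar sets in $\He$ have zero area \cite{AK}. Every topological surface in $\He$ has Hausdorff dimension at least $3$ \cite[\S2.1]{Gromov}. A smooth surface has, at most of its points, a tangent that is bi-Lipschitz to the product of a line and a snowflaked line, and this product is not quasisymmetric to $\R^2$ \cite{MT}. Nevertheless, we prove the following.

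\begin{thm}\label{thm:main}
For every $\e>0$ there exists a quasisymmetric embedding $f:\R^2\to\He$ whose image has Assouad dimension at most $3+\e$.
\end{thm}

To our knowledge, the existence of such an embedding was open even without the bound on the dimension. The plane cannot be replaced by $\R^3$, since open subsets of $\He$ have conformal dimension $4$ \cite{MT}. Hence $\R^k$ embeds quasisymmetrically into $\He$ exactly when $k\le 2$.

\begin{cor}\label{cor:main}
\begin{enumerate}[(i)]
\item The group $\He$ is a quasisymmetrically universal target for subsets of the plane, for quasiconformal trees with uniformly separated branch points, and for Ahlfors $2$-regular, linearly locally connected metric $2$-spheres.
\item Real hyperbolic $3$-space embeds quasi-isometrically into the complex hyperbolic plane.
\end{enumerate}
\end{cor}

The idea behind Theorem \ref{thm:main} is to make a graph horizontal, apply a very large dilation, and repeat. The same idea applies to \emph{Gromov's H\"older equivalence problem} \cite[\S0.5]{Gromov}, which asks for which $\alpha$ there is a locally $\alpha$-H\"older homeomorphism from $\R^3$ to $\He$. The identity map gives $\alpha=1/2$, and the dimension bound for surfaces gives $\alpha\le 2/3$. Gromov conjectured that $1/2$ is the right value, even for embeddings of a $2$-disc. The conjecture holds under additional regularity assumptions; see \cite{LZ,BHW,HMS}. In the other direction, Wenger and Young \cite{WY} constructed proper, degree one, locally $\alpha$-H\"older maps $\R^3\to\He$ for all $\alpha<2/3$. Their maps are far from injective. We show that injectivity costs nothing in the exponent.

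\begin{thm}\label{thm:holder}
For every $\alpha\in(0,2/3)$ there exists a homeomorphism $h:\R^3\to\He$ that is locally $\alpha$-H\"older continuous.
\end{thm}

The proof of Theorem \ref{thm:main} proceeds by repeated subdivision, as do the constructions of trees in \cite{BM22,CIV} and of fractal quasispheres in \cite{Meyer}. For surfaces, the difficulty is that conformal distortion accumulates from one generation to the next. We arrange that each step forgets the distortion of the previous ones. Given a surface with a fine graph on it, we isotope the surface so that it is a horizontal plane near each vertex and is ruled by horizontal curves along each edge. After a large dilation, a neighborhood of the graph has a standard conformal shape, however complicated the isotopy was. The faces are distorted enormously. This does no harm, because each of them is a disc inside a standard collar, and the Riemann mapping theorem absorbs the distortion. The ruled bands are modeled on the Legendrian rulings and divides of convex surface theory \cite{Honda}. To keep the constants uniform we reduce to finitely many local models, a device that goes back to Carleson and to Tukia and V\"ais\"al\"a \cite{TV82}.

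For Theorem \ref{thm:holder} we construct an expanding map of a compact quotient of $\He$ that is homotopic to a dilation but has a much smaller Lipschitz constant. The homeomorphism $h$ is the conjugacy between the two, obtained as in Shub's theorem \cite{Shub}. Horizontal triangulations come from Gromov \cite{Gromov} and Young \cite{Young}. The rearrangement of cells that produces the exponent $2/3$ is due to Wenger and Young \cite{WY}, after Kaufman \cite{Kaufman}. The new step is to carry out this rearrangement on handles, in the manner of the fitted diffeomorphisms of Smale, Shub, and Sullivan \cite{SS}. This gives a homeomorphism whose iterates contract so slowly that the contraction can be undone at negligible cost.

We do not decide the endpoint $\alpha=2/3$, and the two theorems are proved with different maps. This leaves the following questions.

\begin{question}
For which $\alpha$ does the snowflake $(\R^2,|\cdot|^\alpha)$ bi-Lipschitz embed into $\He$? Does $\R^{2n}$ embed quasisymmetrically into the $n$-th Heisenberg group when $n\ge2$?
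\end{question}

\subsection*{Outline of the paper}
Section \ref{sec:prelim} contains background. In Section \ref{sec:graphs} we show that a neighborhood of a graph controls the quasiconformal type of a surface. In Section \ref{sec:ruled} we construct ruled surfaces and study their dilations, and in Section \ref{sec:step} we obtain the inductive step for Theorem \ref{thm:main}. Section \ref{sec:expanding}, which depends only on Section \ref{sec:prelim}, contains the construction of the expanding map. The results stated above are proved in Section \ref{sec:finale}.

\section{Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\simeq B$ if $A\lesssim B\lesssim A$. A constant is \emph{absolute} if it depends on nothing. PL stands for piecewise linear.

\subsection{The Heisenberg group}
We take $\He=\C\times\R$, with coordinates $(\zeta,z)$, $\zeta=x+iy$, and product
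\[ (\zeta,z)\cdot(\zeta',z')=\big(\zeta+\zeta',\,z+z'+\tfrac12\operatorname{Im}(\bar\zeta\zeta')\big). \]
The contact form $\theta=dz-\frac12(x\,dy-y\,dx)$ is left invariant. A curve on which $\theta$ vanishes is \emph{horizontal}, and a smooth embedded horizontal arc is \emph{Legendrian}. Set
\[ g_\lambda=dx^2+dy^2+\lambda^2\theta^2. \]
Let $d_R$ be the distance of the Riemannian metric $g_1$. The Carnot--Carath\'eodory distance $d$ is the infimum of the $g_1$-lengths of horizontal curves. Both distances are left invariant, and
\[ d_R\le d\lesssim d_R+\sqrt{d_R}. \]
Balls and diameters in $\He$ refer to $d$ unless we say otherwise. The dilation $\delta_\lambda(\zeta,z)=(\lambda\zeta,\lambda^2z)$ is an automorphism that multiplies $d$ by $\lambda$, and $\delta_\lambda^*g_1=\lambda^2g_\lambda$. For $\lambda\ge1$ it multiplies $d_R$-distances by a factor between $\lambda$ and $\lambda^2$.

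Left translations, right translations, and dilations are affine maps of $\R^3$. The lattice $\Gamma=\Z[i]\times\frac12\Z$ acts freely and cocompactly on the left, and $\delta_\lambda\Gamma\subset\Gamma$ when $\lambda$ is a positive integer.

For $\lambda\geq1$, a horizontal segment, a compact smooth or polyhedral surface, and a bounded set can be covered by
\begin{equation}\label{eq:cover}
O(\lambda),\qquad O(\lambda^3),\qquad O(\lambda^4)
\end{equation}
balls of radius $1/\lambda$, respectively. Indeed, such a ball has volume comparable to $\lambda^{-4}$, and the $1/\lambda$-neighborhood of a surface has volume $O(1/\lambda)$.

A point $p$ of a smooth surface $\Sigma\subset\He$ is \emph{characteristic} if $\theta$ vanishes on $T_p\Sigma$. In that case $p^{-1}\Sigma$ is, near the origin, a graph
\[ z=q_p(\zeta)+O(|\zeta|^3) \]
for a quadratic form $q_p$. The \emph{horizontal plane at $p$} is $p\cdot\{z=0\}$.

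We use two standard facts from contact topology; see \cite[\S3.3]{Geiges} and \cite[\S2]{Etnyre}. Let $\gamma$ be a smooth arc that is Legendrian near its endpoints.
\begin{enumerate}
\item[(L1)] There is an ambient isotopy, supported in a given neighborhood of $\gamma$ and fixed near the endpoints, that makes $\gamma$ Legendrian.
\item[(L2)] Suppose that $\gamma$ has a framing, which the isotopy carries along. Each stabilization (added zigzag) of the Legendrian arc lowers by $1$ the number of turns that the contact planes make along it relative to the framing. Turns are signed using the orientation $\theta\wedge d\theta$.
\end{enumerate}

\subsection{Quasisymmetric maps}
An embedding $f:X\to Y$ is \emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if $d_X(x,a)\le t\,d_X(x,b)$ implies $d_Y(f(x),f(a))\le\eta(t)\,d_Y(f(x),f(b))$. A $K$-quasiconformal embedding of a planar disc into the plane is $\eta$-quasisymmetric on the concentric disc of half the radius, with $\eta$ depending only on $K$. We refer to \cite[Chapters 10 and 11]{Heinonen} and \cite{LV} for the basic theory.

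\begin{rem}\label{rem:trees}
No compact metric space $Y$ is a universal target for arcs of bounded turning. Since an arc is a tree without branch points, both parts of \cite[Question 1.10]{CIV} have a negative answer. To see this, cover $Y$ by $N_k$ sets of diameter at most $2^{-k}$, and set
\[ \omega(t)=t+\sup_{k\ge1}\tfrac2k\min\{1,2N_kt\}. \]
The arc $X=([0,1],\omega(|s-t|))$ has bounded turning, and it cannot be covered by $N_k$ sets of diameter at most $1/k$. But the inverse of a quasisymmetric embedding $X\to Y$ is H\"older continuous \cite[Corollary 11.5]{Heinonen}, and would provide such a cover for large $k$.
\end{rem}

\subsection{Families of finite type}\label{sec:finite}
A \emph{configuration} is a properly embedded surface in $\He$, possibly with additional data such as a graph drawn on it. A family of configurations has \emph{finite type} if, for every bounded set $B$, the $\Gamma$-translates of its members leave only finitely many different traces on $B$.

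We shall modify configurations in rounds: near the vertices of the graph, then along the edges, then inside the faces. Within a round, each modification is determined by the configuration in a bounded neighborhood of one cell, and different modifications do not interact. We always make one choice for each $\Gamma$-class of such neighborhoods and transport it by $\Gamma$. A round then involves finitely many choices, and it turns a family of finite type into a family of finite type.

\section{Whitney graphs and quasiconformal gluing}\label{sec:graphs}

Let $\tau:\R^2\to(0,\infty)$ be $\frac1{10}$-Lipschitz. The maximal dyadic squares $Q$ of side length at most $\inf_Q\tau$ tile the plane. Their side lengths are comparable to $\tau$, and the side lengths of two touching squares have ratio at most $2$. Join the center of each square to all corners of squares that lie on its boundary. This triangulates the plane by right isosceles triangles, with at most $8$ triangles at each vertex.

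The \emph{Whitney graph} $G$ of $\tau$ is the dual graph, drawn by joining the barycenter of each triangle to the midpoints of its sides. It is trivalent, and its faces are Jordan domains bounded by at most $8$ edges.

Cutting off the corners of a triangle at one third of each side leaves an affine image of a regular hexagon. The union $N(G)$ of these hexagons is a neighborhood of $G$. We also use a model for $N(G)$ that is built from a regular hexagon for each vertex of $G$ and a square for each edge, the squares being attached to alternate sides of the hexagons. The graph $G$ runs along the middle of the squares to the centers of the hexagons. A fixed symmetric PL map from a hexagon with three half-squares onto a hexagon identifies the model with $N(G)$, quasiconformally with an absolute constant.

\begin{prop}\label{prop:gluing}
Let $G$ be a Whitney graph, let $\Sigma$ be a Riemannian surface, and let $F:\R^2\to\Sigma$ be a homeomorphism. Suppose that $\phi:N(G)\to\Sigma$ is a $K$-quasiconformal embedding that sends each vertex and each edge of $G$ to its image under $F$. Then there is a $K'$-quasiconformal homeomorphism $\R^2\to\Sigma$ that sends each closed face of $G$ to its image under $F$. Here $K'$ depends only on $K$.
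\end{prop}

\begin{proof}
Let $\Omega$ be a face. The interior $A$ of $\Omega\cap N(G)$ is an annulus along $\partial\Omega$. It has finitely many possible shapes up to similarity, so its modulus is bounded below. Its image $\phi(A)$ is an annulus along $\partial F(\Omega)$. This annulus lies in $F(\Omega)$, because edges of $F(G)$ emanate from the other side of that curve.

Identify the Jordan domains $\Omega$ and $F(\Omega)$ conformally with the unit disc, in such a way that neither annulus contains $0$. By Gr\"otzsch's theorem, $A$ contains $\{r_0<|w|<1\}$ for an absolute $r_0<1$. By reflection, $\phi$ extends to a $K$-quasiconformal embedding of $\{r_0<|w|<1/r_0\}$ into the plane. Hence its restriction to the unit circle is uniformly quasisymmetric on all arcs of a fixed length, and therefore on the whole circle. The Beurling--Ahlfors extension gives a $K'$-quasiconformal map $\Omega\to F(\Omega)$ with the boundary values of $\phi$.

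These maps fit together to a homeomorphism $\R^2\to\Sigma$. It is $K'$-quasiconformal, because a locally finite union of segments is removable.
\end{proof}

Note that no assumption is made on the geometry of $\Sigma$ outside $\phi(N(G))$.

\section{Ruled surfaces and their dilations}\label{sec:ruled}

A \emph{smooth pair} $(\Sigma,G)$ consists of a smooth properly embedded surface $\Sigma\subset\He$ and a graph $G\subset\Sigma$, with smooth edges that have distinct directions at each vertex, such that $(\Sigma,G)$ is homeomorphic to the plane with a Whitney graph. In this section we isotope smooth pairs into a position in which large dilations act in a controlled way.

\subsection{Ruled bands}
Let $\gamma:[0,\ell]\to\He$ be a Legendrian arc, parametrized by arclength, that is a straight segment near each endpoint. Its projection to $\C$ is an immersed curve, with curvature $\kappa$, say. Let $(s,n)$ be normal coordinates along the projection, regarded as functions on a thin tube around $\gamma$, and put $v=n-\kappa(s)n^2/2$. Then $dx\wedge dy=ds\wedge dv$, so the form $\theta-v\,ds$ is closed. It has a primitive $w$ that vanishes on $\gamma$. Thus $(s,v,w)$ are coordinates on the tube, and if the tube is thin enough, then
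\begin{equation}\label{eq:tube}
\theta=dw+v\,ds,\qquad \tfrac12(ds^2+dv^2)\le dx^2+dy^2\le 2(ds^2+dv^2).
\end{equation}
Where $\gamma$ runs along the $x$-axis, these coordinates are $s=x+\text{const}$, $v=y$, and $w=z-xy/2$.

A \emph{profile} is a smooth function $\beta:[0,\ell]\to\R$ with the following properties:
\begin{enumerate}[(i)]
\item $|\beta''|\le1$;
\item $\beta(s)=s^2/2$ near $0$, and $\beta(s)=\pm(\ell-s)^2/2$ near $\ell$;
\item the zeros of $\beta$ in $(0,\ell)$ are simple, and near each of them $\gamma$ is straight and $\beta$ is affine.
\end{enumerate}
There are arbitrarily $C^1$-small profiles with any given number of zeros in $(0,\ell)$. To get one, take a small multiple of a function that satisfies (iii) and is a nonzero constant near each end, and modify it on two short intervals at the ends.

For a sufficiently small profile, the \emph{ruled band} along $\gamma$ is the set
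\begin{equation}\label{eq:band}
(s,v,w)=\big(s,\,u\beta'(s),\,-u\beta(s)\big),\qquad 0\le s\le\ell,\quad |u|\le1/\sqrt3 .
\end{equation}
The \emph{wide band} is defined in the same way with $|u|\le1$. Both are embedded surfaces for $0<s<\ell$, and on them
\begin{equation}\label{eq:thetaband}
\theta=-\beta(s)\,du .
\end{equation}
So the curves $u=\text{const}$ are horizontal.

We record three properties of these bands. First, near $s=0$ formula \eqref{eq:band} reads $y=ux$, $z=0$, after a left translation and a rotation. The same holds near $s=\ell$. So near each endpoint the band is a sector of the horizontal plane there, with opening angle $\pi/3$, or $\pi/2$ for the wide band.

Second, by \eqref{eq:thetaband}, the other characteristic points lie over the zeros of $\beta$. Near such a zero the band is a piece of the quadric $z=-xy/2$, again up to a left translation and a rotation. Hence
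\begin{equation}\label{eq:qband}
|q_p(\zeta)|\le\tfrac14|\zeta|^2\quad\text{at every characteristic point $p$ of a wide band.}
\end{equation}

Third, the frame $(\partial_s,\partial_w,\partial_v)$ is positively oriented. In the $(w,v)$-plane normal to $\gamma$, the contact plane has the constant direction $(0,1)$ and the band has the direction $(-\beta,\beta')$. The latter crosses the $v$-axis counterclockwise at each simple zero of $\beta$. So each additional zero lowers by $1/2$ the number of turns of the contact planes relative to the band.

\subsection{Making a surface ruled}

\begin{definition}\label{def:ruled}
A smooth pair $(\Sigma,G)$ is \emph{ruled} if the following hold.
\begin{enumerate}[(i)]
\item Near each vertex $p$, the surface $\Sigma$ is the horizontal plane at $p$, and the edges are segments meeting at angles $2\pi/3$.
\item Each edge is Legendrian, and $\Sigma$ contains a ruled band along it. Different bands meet only at vertices.
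\item At every characteristic point $p$ of $\Sigma$ we have $|q_p(\zeta)|\le|\zeta|^2$.
\end{enumerate}
The bands and their profiles are regarded as part of the configuration.
\end{definition}

\begin{prop}\label{prop:ruled}
Let $\mathscr F$ be a family of smooth pairs of finite type, all of whose faces have diameter at most $\e$. Then there is a family $\mathscr F'$ of ruled pairs of finite type such that each member of $\mathscr F$ is carried to a member of $\mathscr F'$ by a homeomorphism that moves points by at most $4\e$.
\end{prop}

\begin{proof}
We use three rounds, as in \S\ref{sec:finite}. The first and third move points arbitrarily little. The second takes place in disjoint sets of diameter at most $2\e$.

\emph{Vertices.} An ambient isotopy in a small ball around each vertex achieves (i).

\emph{Edges.} Each edge is now Legendrian near its endpoints. Apply (L1) to make it a Legendrian arc $\gamma$, and carry $\Sigma$ along. Let $m$ be the number of turns of the contact planes along $\gamma$ relative to $\Sigma$. Since $\Sigma$ is horizontal at both endpoints, $m\in\frac12\Z$. By (L2) we can make $m$ as negative as we wish. On the other hand, every sufficiently negative half-integer is the number of turns relative to an arbitrarily thin wide band along $\gamma$, as we see by choosing the number of zeros of the profile. The threshold here does not depend on $\gamma$.

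So we may choose a wide band that has the same core and the same twisting as a strip of $\Sigma$ along $\gamma$, and that agrees with this strip near the vertices. By uniqueness of tubular neighborhoods, an ambient isotopy carries the strip onto the band. It can be supported in a thin neighborhood of the band and the strip, away from the vertices. The three sectors at a vertex have opening angle $\pi/2$, so these supports are disjoint for different edges. This gives (ii), with wide bands.

\emph{Faces.} Let $N^+$ be the union of the wide bands and of small horizontal discs around the vertices. Let $N^-$ be the union of the ruled bands and of smaller discs. Then $N^-$ lies in the interior of $N^+$ in $\Sigma$.

The characteristic points are the zeros of the form $\theta|_\Sigma$. By transversality, an arbitrarily $C^2$-small perturbation of a face, supported off $N^-$, makes all zeros outside the interior of $N^+$ nondegenerate. The zeros in the perturbed $N^+$ satisfy (iii), by \eqref{eq:qband} and continuity. In each face there remain finitely many nondegenerate zeros, and we treat them one at a time.

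Translate such a zero to the origin, and write the surface as $z=q(\zeta)+b(\zeta)$, with $q$ quadratic and $b=O(|\zeta|^3)$. The linear part of $\theta|_\Sigma$ is $dq-\frac12(x\,dy-y\,dx)$, whose determinant is $\det\Hess q+\frac14$. The quadratic forms for which this is positive form a connected set containing $0$. Those for which it is negative form a connected set containing $xy$. So there is a smooth path $(q_t)_{0\le t\le1}$ from $q_0=q$ to $q_1\in\{0,xy\}$ and a constant $c>0$ such that
\[ \big|dq_t-\tfrac12(x\,dy-y\,dx)\big|\ge c|\zeta|\qquad\text{for all $t$ and $\zeta$}. \]
Given a small $a>0$, choose a smooth function $t(\zeta)\in[0,1]$ that equals $1$ near the origin, vanishes for $|\zeta|\ge a$, and satisfies $|dt|\le a/|\zeta|$. Replace the surface by the graph
\[ z=q_{t(\zeta)}(\zeta)+b(\zeta). \]
For $|\zeta|\le a$, the restriction of $\theta$ to this graph has norm at least $(c-O(a))|\zeta|$. So the origin is the only characteristic point there, and its quadratic form is now $q_1$. This gives (iii).
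\end{proof}

\subsection{Large dilations}

\begin{definition}
A smooth properly embedded surface $\Sigma\subset\He$ is \emph{thick} if, for every $p\in\Sigma$, the two open Euclidean balls of radius $1/4$ tangent to $p^{-1}\Sigma$ at the origin are disjoint from $p^{-1}\Sigma$.
\end{definition}

A thick surface has bounded geometry with absolute constants. That is, in a Euclidean ball of absolute radius about the origin, $p^{-1}\Sigma$ is a single graph over its tangent plane, with absolutely bounded second derivatives.

The next proposition is the heart of the proof of Theorem \ref{thm:main}. The family enters its conclusions only through $\lambda_0$.

\begin{prop}\label{prop:dilate}
There is an absolute constant $K_1$ with the following property. For every family of ruled pairs of finite type there exists $\lambda_0$ such that, for all $\lambda\ge\lambda_0$ and all $(\Sigma,G)$ in the family,
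\begin{enumerate}[(i)]
\item the surface $\delta_\lambda\Sigma$ is thick;
\item there is a $K_1$-quasiconformal embedding $N(G)\to(\Sigma,g_\lambda)$ that sends each vertex and each edge to the corresponding one in $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that (i) fails for a sequence $\lambda_j\to\infty$, at points $\delta_{\lambda_j}p_j$ with $p_j\in\Sigma_j$. Translate by $\Gamma$ and pass to a subsequence. We may then assume that $p_j\to p$, and that near $p$ all the $\Sigma_j$ coincide with one surface $\{\rho=0\}$, where $d\rho\neq0$. Taylor's formula gives
\[ \rho\big(p_j\cdot\delta_{1/\lambda_j}(\zeta,z)\big)=\lambda_j^{-1}L_j(\zeta)+\lambda_j^{-2}\big(c_jz+Q_j(\zeta)\big)+O(\lambda_j^{-3}) \]
in $C^2$ on compact sets. Here the linear forms $L_j$, the numbers $c_j$, and the quadratic forms $Q_j$ converge.

If $\lambda_j|L_j|\to\infty$ along a subsequence, then the surfaces $\delta_{\lambda_j}(p_j^{-1}\Sigma_j)$ subconverge to a vertical plane. Otherwise $p$ is characteristic, $\lim c_j\ne0$, and they subconverge to a graph $z=L(\zeta)+q_p(\zeta)$ with $L$ linear. By Definition \ref{def:ruled}(iii), this function has Hessian of norm at most $2$. In both cases the limit misses its two tangent balls of radius $1/2$ at the origin. The convergence is in $C^2$ on compact sets and has multiplicity one. So for large $j$ the tangent balls of radius $1/4$ are missed, a contradiction.

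For (ii), take at each vertex the regular hexagon of inradius $1/\lambda$ in the horizontal plane, with three of its sides perpendicular to the three edges. Along each edge take the part $1/\lambda\le s\le\ell-1/\lambda$ of the ruled band. Since the bands end in sectors of angle $\pi/3$, these parts are attached along entire sides of the hexagons, and $u$ is a linear parameter on those sides.

With the metric $g_\lambda$, each hexagon is similar to the hexagon of inradius $1$ with the metric $g_1$. So the linear map from the model hexagon is quasiconformal with an absolute constant.

On a band we have $|u\beta''|\le1$. Hence \eqref{eq:tube} and \eqref{eq:thetaband} give, with absolute constants,
\[ g_\lambda\simeq ds^2+(u\beta''ds+\beta'du)^2+\lambda^2\beta^2du^2\simeq ds^2+(\beta'^2+\lambda^2\beta^2)\,du^2 . \]
The last metric is conformal to $d\xi^2+du^2$, where $d\xi=(\beta'^2+\lambda^2\beta^2)^{-1/2}ds$. In the coordinates $(\xi,u)$ our part of the band is a rectangle of width $2/\sqrt3$ and length
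\begin{equation}\label{eq:length}
\int_{1/\lambda}^{\ell-1/\lambda}\frac{ds}{\sqrt{\beta'^2+\lambda^2\beta^2}}\ \xrightarrow{\ \lambda\to\infty\ }\ 2\int_1^\infty\frac{d\sigma}{\sqrt{\sigma^2+\sigma^4/4}} .
\end{equation}
To verify the limit, substitute $\sigma=\lambda s$ on the initial interval where $\beta=s^2/2$, and similarly at the other end. On the remaining interval $\beta'^2+\beta^2$ is bounded below, so its contribution tends to $0$ by dominated convergence.

The limit in \eqref{eq:length} is a positive absolute constant, and only finitely many profiles occur in the family. So for large $\lambda$ the affine maps from the model square onto these rectangles are quasiconformal with an absolute constant. They agree with the maps of the hexagons on common sides, which proves (ii).
\end{proof}

\section{The inductive step}\label{sec:step}

Let $K_0$ be the constant $K'$ of Proposition \ref{prop:gluing} for $K=K_1$. It is absolute. We call $F:\R^2\to\He$ a \emph{good map} if it is a $K_0$-quasiconformal homeomorphism onto a thick surface, equipped with the metric induced by $g_1$. For example,
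\[ F_0(x_1,x_2)=(x_1+0i,\,x_2) \]
is good, since it is a Riemannian isometry onto a vertical plane. The goal of this section is the following proposition.

\begin{prop}\label{prop:step}
For every $\e>0$ there exist $\lambda_0$ and $C$ such that, for every $\lambda\ge\lambda_0$ and every good map $F$, there is a good map $F'$ with
\[ d\big(\delta_\lambda^{-1}F'(x),F(x)\big)\le\e\qquad\text{for all $x\in\R^2$}. \]
Moreover, the part of $F'(\R^2)$ in any ball of radius $\lambda$ can be covered by $C\lambda^3$ balls of radius $1$.
\end{prop}

We first attach a local scale to each good map.

\begin{lem}\label{lem:scale}
There are an absolute constant $\rho_0>0$ and absolute functions $\omega,c:(0,1]\to(0,\infty)$, with $\omega(a)\to0$ as $a\to0$, such that the following holds. For every good map $F$ there is a function $r_F:\R^2\to(0,\infty)$ such that, for $0<a\le1$,
\begin{enumerate}[(i)]
\item if $|x-y|\le a\,r_F(x)$, then $d(F(x),F(y))\le\omega(a)$;
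\item if $|x-y|\ge a\,r_F(x)$, then $d(F(x),F(y))\ge c(a)$;
\item if $|x-y|\le r_F(x)$ or $d_R(F(x),F(y))\le\rho_0$, then $|x-y|\lesssim r_F(x)\simeq r_F(y)$, with absolute constants.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma=F(\R^2)$. By thickness, near each of its points $\Sigma$ is a disc of absolute size that is uniformly bi-Lipschitz to a Euclidean disc. Since $F^{-1}$ is $K_0$-quasiconformal, there are absolute $\rho_0$ and $\eta_0$ such that $F^{-1}$ is $\eta_0$-quasisymmetric, with respect to $d_R$, on the part of $\Sigma$ in any $d_R$-ball of radius $3\rho_0$ centered on $\Sigma$. Let $r_F(x)$ be the distance from $x$ to the nearest point $x'$ with $d_R(F(x),F(x'))=\rho_0$.

Comparing $y$ with $x'$ gives (i) and (ii); note that (ii) is trivial when $d_R(F(x),F(y))>\rho_0$. In (iii), the first hypothesis implies the second. The images of $x,x',y,y'$ then lie in one ball of radius $3\rho_0$. By quasisymmetry, $|x-x'|$ and $|y-y'|$ are both comparable to the diameter of the preimage of this ball.
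\end{proof}

Next we pass from good maps to a family of finite type.

\begin{lem}\label{lem:finite}
For every $\e>0$ there is a family $\mathscr F$ of smooth pairs of finite type, with faces of diameter at most $\e$, that has the following property. For every good map $F$ there are a Whitney graph $G$ and a homeomorphism $F_1$ from $(\R^2,G)$ onto a member of $\mathscr F$ such that $d(F_1,F)\le\e$ everywhere.
\end{lem}

\begin{proof}
All parameters in this proof depend only on $\e$. Let $\Sigma=F(\R^2)$. For a small $a>0$ put
\[ \tau(x)=a\inf_y\big(r_F(y)+|x-y|\big). \]
This function is $a$-Lipschitz, and $\tau\simeq a\,r_F$ by Lemma \ref{lem:scale}(iii). Let $G$ be its Whitney graph. By Lemma \ref{lem:scale}(i) we can fix $a$ so that the faces of $F(G)$ have diameter much smaller than $\e$ and $\rho_0$.

By Lemma \ref{lem:scale}(ii) there is $r_1>0$ such that the discs of radius $2r_1$ in $\Sigma$ about the vertices of $F(G)$ are disjoint, and each of them meets only the three edges at its center. By (i) and (ii) there is $r_2\in(0,r_1)$ such that, outside the discs of radius $r_1$, distinct edges are at distance at least $r_2$ from each other.

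Since $\Sigma$ has bounded geometry, it has a triangulation by nearly flat triangles of size comparable to a given $r_3\ll r_2$, with angles bounded below; see \cite[Chapter IV]{Whitney}. For each edge of $F(G)$, take the subarc from its last exit from the $r_1$-disc at one end to its next entry into the $r_1$-disc at the other end. Replace this subarc by a simple path in the $1$-skeleton that lies within $O(r_3)$ of it. In each disc, join the three resulting endpoints by a tripod in the $1$-skeleton. The new graph is isomorphic to $F(G)$ and has the same cyclic orders at the vertices. By the Schoenflies theorem, the isomorphism extends over the faces to a homeomorphism of $\Sigma$. Corresponding faces are small and close to each other, so this homeomorphism moves points by much less than $\e$.

Now move each vertex of the triangulation to a nearest point of $\delta_{1/N}\Gamma$, where the integer $N$ is large in terms of $r_3$, and replace the triangles by affine ones. We obtain an embedded polyhedral surface, homeomorphic to $\Sigma$ by a map close to the identity, with a graph in its $1$-skeleton. The set $\delta_{1/N}\Gamma$ is discrete and $\Gamma$-invariant, $\Gamma$ acts by affine maps, and the triangles have bounded diameter. So the configurations obtained from all good maps form a family of finite type. Rounding the corners of the surface and of the graph, first at vertices and then along edges, preserves finite type and completes the proof.
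\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Apply Lemma \ref{lem:finite} and then Proposition \ref{prop:ruled}, both with $\e/20$ in place of $\e$. We get a family $\mathscr F'$ of ruled pairs of finite type that depends only on $\e$. Let $\lambda_0$ be given by Proposition \ref{prop:dilate} for this family.

Given $F$, there are a Whitney graph $G$ and a homeomorphism $F_2$ from $(\R^2,G)$ onto a pair $(\Sigma,G')\in\mathscr F'$ with $d(F_2,F)\le\e/4$, such that the faces of $G'$ have diameter at most $\e/2$. Let $\lambda\ge\lambda_0$. Propositions \ref{prop:dilate}(ii) and \ref{prop:gluing} give a $K_0$-quasiconformal homeomorphism $F_3:\R^2\to(\Sigma,g_\lambda)$ that has the same image as $F_2$ on each closed face. In particular $d(F_3,F)\le\e$.

Put $F'=\delta_\lambda\circ F_3$. The map $\delta_\lambda:(\Sigma,g_\lambda)\to(\delta_\lambda\Sigma,g_1)$ is conformal, and $\delta_\lambda\Sigma$ is thick by Proposition \ref{prop:dilate}(i). So $F'$ is good. The covering estimate follows from \eqref{eq:cover}, applied to the finitely many local pieces of surfaces in $\mathscr F'$.
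\end{proof}

\section{Expanding maps with small Lipschitz constant}\label{sec:expanding}

In this section Lipschitz constants refer to $d_R$, so that $\Lip(\delta_\nu)=\nu^2$ for $\nu\geq1$. We show that a bounded change lowers the exponent almost to $3/2$ and keeps the map expanding.

\begin{prop}\label{prop:expanding}
For every $\alpha\in(0,2/3)$ there exist $\nu\ge2$ and a homeomorphism $E:\He\to\He$ such that $\sup_pd(E(p),\delta_\nu p)<\infty$ and
\[ 2\,d_R(p,p')\le d_R(E(p),E(p'))\le\nu^{1/\alpha}d_R(p,p')\qquad\text{for all $p,p'\in\He$}. \]
\end{prop}

For a positive integer $\lambda$, we say that a map $P:\He\to\He$ is \emph{$\lambda$-equivariant} if $P(\gamma p)=\delta_\lambda(\gamma)P(p)$ for all $\gamma\in\Gamma$. A $\lambda$-equivariant homeomorphism is at bounded distance from $\delta_\lambda$. If it is locally bi-Lipschitz, then it is bi-Lipschitz.

We use the PL disc theorem in two forms \cite[Chapters 3 and 4]{RS}.
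\begin{enumerate}
\item[(D1)] Two orientation preserving PL embeddings of a finite disjoint union of $k$-balls into an open $k$-ball differ by a compactly supported PL homeomorphism. If $k=1$, we must assume that the balls appear in the same order.
\item[(D2)] A PL germ of a homeomorphism of the pair $(\R^3,\R^k)$ fixing the origin, which preserves both orientations, extends to a PL homeomorphism of the pair with arbitrarily small support.
\end{enumerate}

\subsection{A horizontal triangulation and its handles}

\begin{lem}\label{lem:triang}
There is a $\Gamma$-invariant triangulation $\mathcal K$ of $\He$, with PL embedded simplices, whose edges are horizontal polygonal arcs.
\end{lem}

\begin{proof}
Since $\Gamma$ acts by affine maps, $\Gamma\backslash\He$ is a compact PL manifold. Triangulate it. Isotope the $1$-skeleton so that the edges leave each vertex along distinct horizontal segments, and then make the edges Legendrian by (L1). Approximate the planar projection of each edge, in position and in direction, by a polygon with the same end segments and the same value of $\int(x\,dy-y\,dx)$. The horizontal lift of this polygon has the same endpoints as the edge and is close to it in position and direction. The resulting polygonal graph is ambient isotopic to the original $1$-skeleton. In dimension three it is therefore the image of that $1$-skeleton under a PL homeomorphism \cite{Moise}. Transport the triangulation by this homeomorphism and lift it to $\He$.
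\end{proof}

Fix $\mathcal K$. In the rest of this section, $C$ denotes constants that depend only on $\mathcal K$ and on the coordinates that we now choose, in a $\Gamma$-invariant way.

Each $3$-simplex of the barycentric subdivision of $\mathcal K$ has vertices $b_0,\dots,b_3$, where $b_j$ is the barycenter of a $j$-simplex. Identify it with
\[ \{(t_0,\dots,t_3)\in[0,1]^4:\max_jt_j=1\} \]
by the PL homeomorphism that sends the barycenter of each face to the indicator vector of that face. This defines PL functions $t_0,\dots,t_3$ on $\He$.

Let $\sigma$ be a $k$-simplex of $\mathcal K$, and let $O_\sigma$ be the open star of its barycenter, which is a component of $\{t_k>0\}$. The ratios $(t_j/t_k)_{j<k}$ and $(t_j/t_k)_{j>k}$ identify $O_\sigma$ with the product of the infinite cones over $\partial\sigma$ and over the link of $\sigma$. Identify these cones with $\R^k$ and $\R^{3-k}$ by positively homogeneous PL homeomorphisms. We get locally bi-Lipschitz coordinates $(u,v)\in\R^k\times\R^{3-k}$ on $O_\sigma$. Write
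\[ \|u\|=\max_{j<k}t_j/t_k,\qquad \|v\|=\max_{j>k}t_j/t_k, \]
where an empty maximum is $0$. Then $\{v=0\}$ is the interior of $\sigma$, and $\{u=0\}$ is the interior of the dual cell $\sigma^*$. The \emph{handle} of $\sigma$ is
\[ H_\sigma=O_\sigma\cap\{t_k=1\}=U_\sigma\times V_\sigma,\qquad U_\sigma=\{\|u\|\le1\},\quad V_\sigma=\{\|v\|\le1\}, \]
and $k$ is its \emph{index}. The handles cover $\He$ and have disjoint interiors. The coordinates $(u,v)$ are PL on $H_\sigma$.

For $0<a<1$, let $\Phi$ be the map that multiplies each $t_j$ by $a^j$ and then divides by the maximum. It is a bi-Lipschitz homeomorphism that commutes with $\Gamma$. On $O_\sigma$ it has the form
\begin{equation}\label{eq:Phi}
\Phi(u,v)=(A_\sigma u,B_\sigma v),\qquad \|A_\sigma^{-1}u\|\le a\|u\|,\quad \|B_\sigma v\|\le a\|v\|,
\end{equation}
where $A_\sigma$ and $B_\sigma$ are PL homeomorphisms. For small $a$, the sets $\Phi(H_\sigma)$ and $\Phi^{-1}(H_\sigma)$ lie in arbitrarily small neighborhoods of $\sigma$ and $\sigma^*$, respectively.

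\subsection{Fitting a dilation to the handles}

\begin{lem}\label{lem:fitted}
For each integer $\lambda\ge2$ there is a $\lambda$-equivariant bi-Lipschitz homeomorphism $P$ of $\He$ with the following properties.
\begin{enumerate}[(i)]
\item If $P(H_\sigma)$ meets $H_\tau$, then $\dim\tau\le\dim\sigma$.
\item If $\dim\tau=\dim\sigma$, then on each of the finitely many components of $H_\sigma\cap P^{-1}(H_\tau)$ the map $P$ is, in handle coordinates, the product of a similarity in $u$ and a similarity in $v$. Both ratios lie between $C^{-1}$ and $C\lambda^{3/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
All choices below are made equivariantly, with respect to $\Gamma$ in the source and $\delta_\lambda\Gamma$ in the target. So there are only finitely many of them.

\emph{Step 1: general position.} Let $D(p)=\delta_\lambda(p)\cdot p_0$, where $p_0$ is a generic point of the unit ball. This map is affine and $\lambda$-equivariant. Each simplex and each dual cell is a union of at most $C$ affine simplices. By Sard's theorem we may assume that the images under $D$ of the pieces of simplices are transverse to the pieces of dual cells, and likewise for their faces. Then
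\begin{equation}\label{eq:miss}
D(\sigma)\cap\tau^*=\emptyset\qquad\text{if }\dim\tau>\dim\sigma .
\end{equation}
If $\dim\tau=\dim\sigma$, then $D(\sigma)$ and $\tau^*$ meet transversally in at most $C$ interior points, which we call \emph{crossings}.

The set $D^{-1}(\tau^*)$ has diameter at most $C$, so each dual cell has at most $C$ crossings. By \eqref{eq:cover} and Lemma \ref{lem:triang}, a simplex of dimension $1$, $2$, or $3$ has at most $C\lambda$, $C\lambda^3$, or $C\lambda^4$ crossings, respectively. In particular,
\begin{equation}\label{eq:count}
\text{a $k$-simplex has at most $C\lambda^{3k/2}$ crossings.}
\end{equation}

\emph{Step 2: product form at the crossings.} Precompose $D$ with a PL homeomorphism that preserves every simplex, and postcompose it with one that preserves every dual cell. Such maps are built skeleton by skeleton, by coning and (D1). In this way we arrange that the $i$-th crossing has the form
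\[ D(c_i,0)=(0,c_i'),\qquad c_i\in\operatorname{int}U_\sigma,\quad c_i'\in\operatorname{int}V_\tau . \]
At this point there is a PL chart $\chi$, defined near the origin of $\R^k\times\R^{3-k}$, in which $D(\sigma)$ and $\tau^*$ are the two factors. Apply (D2) to $D^{-1}\chi$ in the source, preserving $\sigma$, and to $\chi$ in the target, preserving $\tau^*$, inserting reflections of the factors where needed. We can thus change $D$ in an arbitrarily small neighborhood of the crossing so that, near $(c_i,0)$,
\[ D(u,v)=(\phi_i(u),\psi_i(v)) \]
for PL embeddings $\phi_i$ and $\psi_i$. This neighborhood misses the simplices of dimension less than $k$, and its image misses the dual cells of dimension less than $3-k$. So \eqref{eq:miss} still holds and the crossings are unchanged.

\emph{Step 3: thin handles.} Let $P_0=\Phi\circ D\circ\Phi$, with $a$ small. By \eqref{eq:miss}, $P_0$ satisfies (i). Let $\dim\sigma=\dim\tau=k$. If $p\in H_\sigma$ and $P_0(p)\in H_\tau$, then $D\Phi(p)$ is close to both $D(\sigma)$ and $\tau^*$, and hence close to a crossing. By \eqref{eq:Phi} and Step 2, the set $H_\sigma\cap P_0^{-1}(H_\tau)$ is therefore a union of blocks $E_i\times V_\sigma$, one for each crossing of $D(\sigma)$ with $\tau^*$. On the $i$-th block $P_0=f_i\times f_i'$, where
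\[ f_i=A_\tau\phi_iA_\sigma:E_i\to U_\tau,\qquad f_i'=B_\tau\psi_iB_\sigma:V_\sigma\to E_i' \]
are PL homeomorphisms. For fixed $\sigma$, the balls $E_i$ of all its crossings are disjoint and lie in $\{\|u\|<1/2\}$. For fixed $\tau$, the balls $E_i'$ are disjoint and lie in $\{\|v\|<1/2\}$.

\emph{Step 4: rearrangement.} Fix a simplex $\sigma$ of dimension $k\ge1$, and let $\tau_i^*$ be the dual cell at its $i$-th crossing. By \eqref{eq:count}, we can place disjoint similar copies $Q_i$ of the balls $U_{\tau_i}$, scaled by $1/(C\lambda^{3/2})$, in $\{\|u\|<1/2\}\subset U_\sigma$. Choose their orientations, and their order if $k=1$, so that (D1) applies. We obtain a PL homeomorphism $S$, supported in $\{\|u\|<1/2\}$, such that $S(Q_i)=E_i$ and $f_i\circ S:Q_i\to U_{\tau_i}$ is a similarity.

Put $S_t(u)=tS(u/t)$ for $0<t\le1$, and let $S_t$ be the identity for $t\le0$. On $O_\sigma$ define
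\[ R_k(u,v)=\big(S_{\min\{1,\,2-\|v\|\}}(u),\,v\big). \]
The stars of different $k$-simplices are disjoint, so these maps extend by the identity to a bi-Lipschitz homeomorphism $R_k$ of $\He$. It moves only points with $\|u\|<1/2$ and $\|v\|<2$. The handles that contain such a point are determined by $v$, so $R_k$ preserves every handle. Such a point lies in no handle of lower index. If it lies in a handle of higher index, then $t_k>1/2$, so it has $\|u\|>1/2$ in the coordinates of that handle. Consequently $R=R_1R_2R_3$ preserves every handle, and it equals $S\times\mathrm{id}$ on the part $\{\|u\|\le1/2\}$ of $H_\sigma$.

Exchanging the roles of $u$ and $v$, and of $t_j$ and $t_{3-j}$, we obtain a bi-Lipschitz homeomorphism $R'$ that preserves every handle and equals $\mathrm{id}\times S'$ on the part $\{\|v\|\le1/2\}$ of $H_\tau$. Since $\tau^*$ has at most $C$ crossings, we can choose $S'$ so that each $S'\circ f_i'$ is a similarity of ratio $1/C$.

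The map $P=R'\circ P_0\circ R$ satisfies (i). The components in (ii) are the blocks $Q_i\times V_\sigma$, on which $P=(f_i\circ S)\times(S'\circ f_i')$.
\end{proof}

We have no useful bound for the bi-Lipschitz constant of $P$ itself. However, an orbit pays this constant at most three times.

\begin{proof}[Proof of Proposition \ref{prop:expanding}]
Let $P$ be as in Lemma \ref{lem:fitted}. Since $P$ is bi-Lipschitz, almost every forward orbit avoids the boundaries of the handles, and the points where $P$ or the handle coordinates fail to be differentiable. Along such an orbit the index is non-increasing, so it changes at most three times. On each stretch of constant index, the derivative in handle coordinates is a product of the maps described in Lemma \ref{lem:fitted}(ii). By the chain rule there are $C_0\ge1$, independent of $\lambda$, and $M=M(\lambda)\ge1$ such that
\[ \Lip(P^N)\le M(C_0\lambda^{3/2})^N,\qquad \Lip(P^{-N})\le MC_0^N\qquad\text{for all $N\ge1$}. \]
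Let $\mu=\lceil 2MC_0^N\rceil$, and set
\[ E=\delta_\mu\circ P^N,\qquad \nu=\mu\lambda^N . \]
Then $E$ is $\nu$-equivariant, it expands $d_R$ by a factor of at least $2$, and $\Lip(E)\le\mu^2M(C_0\lambda^{3/2})^N$. Therefore
\[ \limsup_{N\to\infty}\frac{\log\Lip(E)}{\log\nu}\le\frac{\log(C_0^3\lambda^{3/2})}{\log(C_0\lambda)} . \]
The right side tends to $3/2<1/\alpha$ as $\lambda\to\infty$. It remains to take first $\lambda$ and then $N$ large.
\end{proof}

\section{Proofs of Theorem \ref{thm:main}, Corollary \ref{cor:main}, and Theorem \ref{thm:holder}}\label{sec:finale}

\begin{proof}[Proof of Theorem \ref{thm:main}]
With $c$ and $\omega$ as in Lemma \ref{lem:scale}, put $c_0=\min\{1,c(1/2)\}$ and $C_1=\omega(1)+1$. Apply Proposition \ref{prop:step} with $c_0/10$ in place of $\e$, and fix $\lambda\ge\max\{\lambda_0,2\}$ such that $C_1/\lambda<c_0/2$. Starting from the vertical plane $F_0$, we obtain good maps $F_n$ with $d(\delta_\lambda^{-1}F_{n+1},F_n)\le c_0/10$. The maps $\delta_\lambda^{-n}F_n$ converge uniformly to a continuous map $f$, and
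\begin{equation}\label{eq:close}
d(\delta_\lambda^nf,F_n)\le c_0/5 .
\end{equation}
Write $r_n=r_{F_n}$. By \eqref{eq:close} and Lemma \ref{lem:scale},
\begin{align}
|x-y|\le r_n(x)\quad&\text{implies}\quad d(f(x),f(y))\le C_1\lambda^{-n},\label{eq:upper}\\
|x-y|\ge \tfrac12r_n(x)\quad&\text{implies}\quad d(f(x),f(y))\ge\tfrac12c_0\lambda^{-n}.\label{eq:lower}
\end{align}

We claim that there is $b>0$, depending only on $\lambda$, such that
\begin{equation}\label{eq:ratio}
b\,r_n(x)\le r_{n+1}(x)\le\tfrac12r_n(x).
\end{equation}
The second inequality follows from \eqref{eq:upper} for $n+1$, \eqref{eq:lower} for $n$, and the choice of $\lambda$. For the first, let $B$ be the disc with center $x$ and radius $r_n(x)$. The set $F_{n+1}(B)$ is connected and has diameter $O(\lambda)$. So any point of it is joined to $F_{n+1}(x)$ by a chain in $F_{n+1}(B)$ whose steps have $d_R$-length at most $\rho_0$, and whose number of steps is bounded in terms of $\lambda$. Applying Lemma \ref{lem:scale}(iii) along the chain, we get $\diam B\le C(\lambda)r_{n+1}(x)$. This proves the claim.

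The function $r_0$ is constant, because $F_0$ is a group homomorphism. For $0<|x-y|\le r_0$, let $n(x,y)$ be the largest $n$ such that $|x-y|\le r_n(x)$. By \eqref{eq:upper} and \eqref{eq:lower},
\[ d(f(x),f(y))\simeq\lambda^{-n(x,y)}, \]
with constants depending on $\lambda$. Suppose that $0<|x-y|\le t|x-y'|$, where both distances are at most $r_0$, and put $n=n(x,y)$ and $n'=n(x,y')$. Then $r_{n+1}(x)<t\,r_{n'}(x)$. By \eqref{eq:ratio}, $t\ge2^{n'-n-1}$ if $n'>n$, and $t\ge b^{n+1-n'}$ otherwise. Hence
\[ \frac{d(f(x),f(y))}{d(f(x),f(y'))}\lesssim\lambda^{n'-n}\lesssim\max\{t^{\kappa},t^{1/\kappa}\} \]
for some $\kappa=\kappa(\lambda)\ge1$. So $f$ is a quasisymmetric embedding on every disc of diameter $r_0$.

By \eqref{eq:close} and the last assertion of Proposition \ref{prop:step}, the part of $f(\R^2)$ in a ball of radius $\lambda^{-n}$ can be covered by $C\lambda^3$ balls of radius $\lambda^{-n-1}$, where $C$ is independent of $n\ge0$ and of $\lambda$. So the image of a disc has Assouad dimension at most $3+\log C/\log\lambda$. This is at most $3+\e$ if $\lambda$ was chosen large enough.

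Finally, for $s>0$ let $\ell_s=d(f(0),f(se_1))$, where $e_1=(1,0)$, and consider the maps
\[ x\mapsto\delta_{1/\ell_s}\big(f(0)^{-1}\cdot f(sx)\big). \]
They are normalized at $0$ and $e_1$, and they are uniformly quasisymmetric on discs that exhaust the plane as $s\to0$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a quasisymmetric embedding of $\R^2$ into $\He$. The covering estimates are invariant under similarities and pass to the limit, so the bound on the Assouad dimension is preserved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $Y$ be the boundary of the complex hyperbolic plane, with a visual metric. The complement of any point of $Y$ is quasim\"obius equivalent to $\He$, and the complement of a point of the round sphere $\mathbb S^2$ is M\"obius equivalent to $\R^2$. So the embedding of Theorem \ref{thm:main} extends to a quasim\"obius embedding $\mathbb S^2\to Y$. Since $\mathbb S^2$ is connected and both spaces are bounded, this embedding is quasisymmetric with a distortion function of power type. By Bonk and Schramm \cite[Theorems 7.4 and 8.2]{BS}, such an embedding between the boundaries of visual Gromov hyperbolic spaces is induced by a quasi-isometric embedding of the spaces. This proves (ii).

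For (i), the case of planar sets is Theorem \ref{thm:main}, and the trees in question embed into the plane by \cite{CIV}. The image of $\mathbb S^2$ omits a point of $Y$. Sending this point to infinity gives a quasim\"obius embedding $\mathbb S^2\to\He$ with bounded image, which is therefore quasisymmetric. Every Ahlfors $2$-regular, linearly locally connected metric $2$-sphere is quasisymmetric to $\mathbb S^2$, by the theorem of Bonk and Kleiner \cite{BK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Let $E$ and $\nu$ be as in Proposition \ref{prop:expanding}, and let $A=\sup_pd(E(p),\delta_\nu p)$. Then
\[ d\big(\delta_\nu^{-n-1}E^{n+1}(p),\delta_\nu^{-n}E^n(p)\big)\le A\nu^{-n-1}. \]
So the maps $\delta_\nu^{-n}E^n$ converge uniformly to a continuous map $h:\He\to\He$ with
\[ h\circ E=\delta_\nu\circ h,\qquad d(h(p),p)\le A . \]

If $h(p)=h(p')$, then $h(E^np)=h(E^np')$, and so $2^nd_R(p,p')\le d_R(E^np,E^np')\le2A$ for all $n$. Thus $h$ is injective. It is proper, since it is at bounded distance from the identity. By invariance of domain it is a homeomorphism onto $\He$.

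Let $0<d_R(p,p')\le1$, and choose $n\ge0$ with $\nu^{-n-1}<d_R(p,p')^\alpha\le\nu^{-n}$. Then $d_R(E^np,E^np')\le1$, and therefore
\[ d(h(p),h(p'))=\nu^{-n}\,d\big(h(E^np),h(E^np')\big)\lesssim\nu^{-n}\lesssim d_R(p,p')^\alpha . \]
Since $d_R$ is locally bi-Lipschitz equivalent to the Euclidean distance on $\R^3$, the proof is complete.
\end{proof}

\begin{thebibliography}{BHW14}

\bibitem[AK00]{AK} L.~Ambrosio and B.~Kirchheim. Rectifiable sets in metric and Banach spaces. \emph{Math. Ann.}, 318:527--555, 2000.

\bibitem[BHW14]{BHW} Z.~M. Balogh, P.~Haj{\l}asz, and K.~Wildrick. Weak contact equations for mappings into Heisenberg groups. \emph{Indiana Univ. Math. J.}, 63:1839--1873, 2014.

\bibitem[BK02]{BK} M.~Bonk and B.~Kleiner. Quasisymmetric parametrizations of two-dimensional metric spheres. \emph{Invent. Math.}, 150:127--183, 2002.

\bibitem[BM20]{BM20} M.~Bonk and D.~Meyer. Quasiconformal and geodesic trees. \emph{Fund. Math.}, 250:253--299, 2020.

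\bibitem[BM22]{BM22} M.~Bonk and D.~Meyer. Uniformly branching trees. \emph{Trans. Amer. Math. Soc.}, 375:3841--3897, 2022.

\bibitem[BS00]{BS} M.~Bonk and O.~Schramm. Embeddings of Gromov hyperbolic spaces. \emph{Geom. Funct. Anal.}, 10:266--306, 2000.

\bibitem[CIV24]{CIV} E.-K. Chrontsios-Garitsis, F.~Ioannidis, and V.~Vellis. Universal quasiconformal trees. arXiv:2411.01726, 2024.

\bibitem[EG26]{EG} S.~Eriksson-Bique and M.~Garg. On universal elements for doubling geodesic trees. arXiv:2609.09110, 2026.

\bibitem[Etn05]{Etnyre} J.~B. Etnyre. Legendrian and transversal knots. In \emph{Handbook of knot theory}, pages 105--185. Elsevier, 2005.

\bibitem[Gei08]{Geiges} H.~Geiges. \emph{An introduction to contact topology}. Cambridge University Press, 2008.

\bibitem[Gro96]{Gromov} M.~Gromov. Carnot--Carath\'eodory spaces seen from within. In \emph{Sub-Riemannian geometry}, volume 144 of \emph{Progr. Math.}, pages 79--323. Birkh\"auser, 1996.

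\bibitem[Hei01]{Heinonen} J.~Heinonen. \emph{Lectures on analysis on metric spaces}. Springer, 2001.

\bibitem[HMS25]{HMS} P.~Haj{\l}asz, J.~Mirra, and A.~Schikorra. H\"older continuous mappings, differential forms and the Heisenberg groups. Preprint, 2025.

\bibitem[Hon00]{Honda} K.~Honda. On the classification of tight contact structures I. \emph{Geom. Topol.}, 4:309--368, 2000.

\bibitem[HS97]{HS} J.~Heinonen and S.~Semmes. Thirty-three yes or no questions about mappings, measures, and metrics. \emph{Conform. Geom. Dyn.}, 1:1--12, 1997.

\bibitem[Kau79]{Kaufman} R.~Kaufman. A singular map of a cube onto a square. \emph{J. Differential Geom.}, 14:593--594, 1979.

\bibitem[LV73]{LV} O.~Lehto and K.~I. Virtanen. \emph{Quasiconformal mappings in the plane}. Springer, second edition, 1973.

\bibitem[LZ13]{LZ} E.~Le~Donne and R.~Z\"ust. Some properties of H\"older surfaces in the Heisenberg group. \emph{Illinois J. Math.}, 57:229--249, 2013.

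\bibitem[Mey10]{Meyer} D.~Meyer. Snowballs are quasiballs. \emph{Trans. Amer. Math. Soc.}, 362:1247--1300, 2010.

\bibitem[Moi77]{Moise} E.~E. Moise. \emph{Geometric topology in dimensions 2 and 3}. Springer, 1977.

\bibitem[MT10]{MT} J.~M. Mackay and J.~T. Tyson. \emph{Conformal dimension: theory and application}. American Mathematical Society, 2010.

\bibitem[RS72]{RS} C.~P. Rourke and B.~J. Sanderson. \emph{Introduction to piecewise-linear topology}. Springer, 1972.

\bibitem[Shu69]{Shub} M.~Shub. Endomorphisms of compact differentiable manifolds. \emph{Amer. J. Math.}, 91:175--199, 1969.

\bibitem[SS75]{SS} M.~Shub and D.~Sullivan. Homology theory and dynamical systems. \emph{Topology}, 14:109--132, 1975.

\bibitem[TV82]{TV82} P.~Tukia and J.~V\"ais\"al\"a. Quasiconformal extension from dimension $n$ to $n+1$. \emph{Ann. of Math. (2)}, 115:331--348, 1982.

\bibitem[Whi57]{Whitney} H.~Whitney. \emph{Geometric integration theory}. Princeton University Press, 1957.

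\bibitem[WY18]{WY} S.~Wenger and R.~Young. Constructing H\"older maps to Carnot groups. Preprint, 2018.

\bibitem[You13]{Young} R.~Young. Filling inequalities for nilpotent groups through approximations. \emph{Groups Geom. Dyn.}, 7:977--1011, 2013.

\end{thebibliography}
\end{document}
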